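# Slowly Converging Singularities of the Mean Curvature Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how fast the mean curvature flow in Euclidean space becomes self-similar at a singularity with compact tangent flow. For every rational $\alpha\in(0,1/4]$, we construct a flow of closed embedded three-dimensional submanifolds of $\mathbb R^{12}$ whose rescalings approach a smooth self-shrinker at the exact rate $|\log(T-t)|^{-\alpha}$. Hence neither the exponent in Schulze's uniqueness theorem nor the Łojasiewicz exponent of the Gaussian area has a positive lower bound in terms of dimension and codimension. The construction rests on an invariant region for the flow near a holomorphic curve whose deformations are obstructed in a prescribed way.

## 1 Introduction

This paper is concerned with the mean curvature flow of closed $n$-dimensional submanifolds $M_t\subset\mathbb R^N$, that is, with the equation
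$$
(\partial_t\mathbf x)^\perp=H, \tag{1.1}
$$
where $\mathbf x$ is the position and $H$ the mean curvature vector. This equation is the gradient flow of the area, and every closed solution becomes singular in finite time.

The reference configurations at a singularity are the self-similar solutions $M_t=\sqrt{-t}\,\Sigma$. Their profiles, the *self-shrinkers*, satisfy
$$
H+\tfrac12\mathbf x^\perp=0. \tag{1.2}
$$
By Huisken's monotonicity formula [13], parabolic rescalings about a singular point converge to such a solution, in general only weakly and along subsequences. Schulze [19] proved that the whole family of rescalings converges if one limit is smooth, closed, embedded and of multiplicity one. His argument works in any codimension and uses the Łojasiewicz–Simon inequality [20]. It bounds the distance to the shrinker by
$$
C\,|\log(T-t)|^{-\alpha}, \tag{1.3}
$$
where $T$ is the singular time. The exponent $\alpha>0$ depends on the shrinker, and the proof gives no information on its size. Uniqueness results for noncompact shrinkers can be found, for instance, in [4, 7].

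Much is known about the rates that are possible in principle. For hypersurfaces, faster than exponential convergence forces the flow to be self-similar [16]. If all Jacobi fields are integrable in the sense of Allard and Almgren [2], the convergence is exponential in $|\log(T-t)|$. In the remaining case, Choi and Hung [5], building on the work of Kurdyka, Mostowski and Parusiński [15], showed that a solution which does not converge exponentially decays like (1.3) with a *rational* exponent $\alpha\in(0,1]$.

Far less is known about the rates that actually occur. The method of Adams and Simon [1], adapted to the Yamabe flow by Carlotto, Chodosh and Rubinstein [3], produces slow solutions at a given degenerate critical point; see also the recent preprint [24]. It does not provide the critical point itself. When the ambient metric may be chosen freely, very degenerate examples can be designed by hand, as Choi and Mantoulidis [6] did for ancient flows. Equation (1.2), however, has no parameter to adjust. The closed non-integrable shrinkers that have been analyzed in detail are the Clifford torus, by Evans, Lotay and Schulze [10], and products of two spheres, by Sun and Zhu [22]. Their Jacobi fields are obstructed at a fixed low order. To our knowledge, it has remained open whether $\alpha$ can be bounded below in terms of $n$ and $N$, and whether exponents other than reciprocals of integers occur.

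We answer both questions: *all rational exponents in $(0,1/4]$ occur for $n=3$ and $N=12$.* The examples have high codimension, and our method says nothing about hypersurfaces or about $n=2$.

The missing freedom comes from algebraic geometry. Holomorphic curves in $\mathbb{CP}^5$ lift to shrinkers under the Hopf map, and their Jacobi fields are the holomorphic normal fields [21]. Mumford [17] discovered that such fields can be obstructed along an entire family of curves. Vakil [23] showed that every singularity defined over $\mathbb Z$ appears in a Hilbert scheme of smooth varieties. His theorem prescribes a local ring, but gives no control on the variety or on the metric in which the flow is a gradient flow. Our task is therefore to find local rings that force a rate of convergence whatever this metric may be.

**Organization of the paper.** Section 2 states our results on (1.1) in self-similar variables. In Section 3, we pass to graphs over a complex submanifold and formulate the main theorems. The results of Section 2 are deduced in Section 4. Section 5 expresses the area and its first variation through the equations of the deformation space, and Section 6 analyzes the equations that we prescribe. The invariant region is constructed in Section 7, and the main theorems are proved in Section 8. Two appendices contain an expansion of the area and the algebraic construction of the curves.

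## 2 Convergence rates for the mean curvature flow

We place the singularity at the origin of space-time and set
$$
\tau=-\log(-t),\qquad \Sigma_\tau=\frac{M_t}{\sqrt{-t}}.
$$
The submanifolds $\Sigma_\tau$ move with velocity $H+\frac12\mathbf x^\perp$, so that shrinkers become stationary. The Gaussian area
$$
F(\Sigma)=(4\pi)^{-n/2}\int_\Sigma e^{-|\mathbf x|^2/4}
$$
is dissipated according to
$$
\frac{d}{d\tau}F(\Sigma_\tau)=-\big\|H+\tfrac12\mathbf x^\perp\big\|^2, \tag{2.1}
$$
where the $L^2$ norm is taken with the same Gaussian weight.

We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. The following two results are consequences of Theorem 3.1 below.

**Corollary 2.1 (Prescribed rates).** *Let $\alpha\in(0,1/4]$ be rational, or let $\alpha=1/2$. There is a mean curvature flow $(M_t)_{-1\le t<0}$ of closed embedded three-dimensional submanifolds of $\mathbb R^{12}$ whose rescalings $\Sigma_\tau$ converge smoothly, with multiplicity one, to a closed embedded shrinker $\Sigma$, and*
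$$
\operatorname{dist}(\Sigma_\tau,\Sigma)\sim\tau^{-\alpha},\qquad F(\Sigma_\tau)-F(\Sigma)\sim\tau^{-1-2\alpha}\qquad\text{as }\tau\to\infty.
$$
*Here $\operatorname{dist}$ is the Hausdorff distance.*

Products with round shrinking spheres give the same rates in every dimension $n\ge3$. In view of [5], the restriction to rational exponents is necessary. We make no claim about the other exponents in $(1/4,1]$.

The bound (1.3) is derived from the Łojasiewicz–Simon inequality
$$
|F(\Sigma')-F(\Sigma)|^{1-\theta}\le C\,\big\|H+\tfrac12\mathbf x^\perp\big\|_{L^2(\Sigma')}, \tag{2.2}
$$
which holds with some $\theta\in(0,1/2]$ for all $\Sigma'$ that are close to $\Sigma$ in $C^3$. Its exponent degenerates as well.

**Corollary 2.2 (Łojasiewicz exponents).** *For the shrinker in Corollary 2.1, inequality (2.2) fails whenever $\theta>\alpha/(1+2\alpha)$. In particular, no $\theta>0$ is admissible for all closed embedded three-dimensional shrinkers in $\mathbb R^{12}$, even if the constant and the neighborhood depend on the shrinker.*

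Symmetry plays an essential role in the construction. Our flows lie on shrinking spheres and are invariant under multiplication by unit complex numbers on $\mathbb R^{12}=\mathbb C^6$. Both properties are preserved by the evolution. Together they remove all unstable modes of our shrinkers, and the neutral modes then determine the asymptotics.

## 3 New variables and main results

After dividing by the symmetry, we are left with a mean curvature flow in $\mathbb{CP}^5$, whose time variable we call $s$. More generally, let $Z$ be a compact Kähler manifold, and let $X\subset Z$ be a compact complex submanifold with normal bundle $N_X$. A section $u$ of $N_X$ that is small in $C^1$ determines the graph
$$
X_u=\{\exp_\sigma u(\sigma):\sigma\in X\}.
$$
In this variable, the mean curvature flow becomes the *perturbation equation*
$$
\partial_su=A^{ij}(\sigma,u,\nabla u)\nabla_i\nabla_ju+f(\sigma,u,\nabla u). \tag{3.1}
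$$
Here $A^{ij}$ is the inverse of the induced metric and $f$ is smooth. Since $X$ is minimal, $u=0$ is a solution.

We introduce the area excess and the norm of the mean curvature,
$$
\mathcal E(u)=\operatorname{Vol}(X_u)-\operatorname{Vol}(X),\qquad \mathcal H(u)=\|H\|_{L^2(X_u)}.
$$
From now on, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to the real Hilbert space $L^2(X)$. By the first variation formula,
$$
|d\mathcal E(u)\varphi|\lesssim\mathcal H(u)\,\|\varphi\|. \tag{3.2}
$$
The fibers of $N_X$ are uniformly transversal to $X_u$, so solutions of (3.1) satisfy
$$
\frac{d\mathcal E}{ds}=-\mathcal H^2,\qquad \|\partial_su\|\lesssim\mathcal H. \tag{3.3}
$$

The complex submanifolds near $X$ are parametrized by the *Douady space* [9], the base of the universal flat family of compact complex subspaces of $Z$. If $Z$ is projective, it is the analytic space associated with the Hilbert scheme. Its tangent space at $X$ is the space $H^0(N_X)$ of holomorphic sections. Its local rings may contain nilpotent elements, and these will slow down the flow.

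We call a rational number $\ell$ *admissible* if $\ell=2$ or $\ell\ge3$, and we set
$$
\alpha=\frac1{2\ell-2}.
$$
These are precisely the exponents in Corollary 2.1. Write $\ell=p/q$ in lowest terms and $p=aq+\nu$ with $0\le\nu<q$. For $x=(x_0,\dots,x_{q-1})\in\mathbb C^q$, and with the abbreviation $x_q=x_0^2$, let $I_\ell$ be the ideal generated by
$$
g_j=x_0x_{j+1}-x_1x_j\quad(1\le j<q),\qquad \mu=x_0^{a-1}x_\nu,\qquad x_j^{p+1}\quad(0\le j<q). \tag{3.4}
$$
These polynomials have integer coefficients and vanish to second order at the origin, which is their only common zero. If $\ell$ is an integer, then simply $I_\ell=(x_0^\ell)$.

We denote by $V_\ell$ the non-reduced point defined by $I_\ell$. We say that $X$ is *of type $\ell$* if the germ of the Douady space at $X$ is isomorphic to $V_\ell\times(\mathbb C^e,0)$ for some $e\ge0$.

Our first main result shows that the type dictates the rate for an open set of initial data.

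**Theorem 3.1.** *Let $\ell$ be admissible and let $X$ be of type $\ell$. There is a set $\mathcal U$ of smooth sections, open in the $C^3$ topology and containing $0$ in its closure, with the following property. For every $u_0\in\mathcal U$, the solution of (3.1) exists for all $s\ge0$ and converges smoothly to a section $u_\infty$ whose graph is complex. For every $j\ge0$,*
$$
\|u(s)-u_\infty\|_{C^j}\sim s^{-\alpha},\qquad \mathcal E(u(s))\sim s^{-1-2\alpha}\qquad\text{for }s\ge1,
$$
*with constants that may depend on $u_0$ and $j$.*

For integer $\ell$, we can describe all small solutions, and the slow ones turn out to be generic.

**Theorem 3.2.** *Let $X$ be of type $\ell$ for an integer $\ell\ge2$. There is $\varepsilon>0$ such that every solution with smooth initial datum $\|u_0\|_{C^3}<\varepsilon$ exists for all $s\ge0$ and converges to a complex graph. The convergence is either exponential or has the rates of Theorem 3.1. The second alternative holds for a $C^3$-open and dense set of these initial data.*

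That the hypothesis can be met in a fixed projective space follows from Vakil's theorem. We give the argument in Appendix B.

**Proposition 3.3.** *For every admissible $\ell$, there is a smooth complex curve of type $\ell$ in $\mathbb{CP}^5$.*

## 4 From holomorphic curves to slow singularities

We now derive the results of Section 2. The lifting of flows through a Riemannian submersion is well known, see for instance [18].

**Proof of Corollary 2.1.** Let $\ell=1+1/(2\alpha)$, and let $X\subset\mathbb{CP}^5$ be a curve of type $\ell$. We normalize the Fubini–Study metric so that the Hopf map $\pi:\mathbb S^{11}\to\mathbb{CP}^5$ is a Riemannian submersion. Theorem 3.1 provides a flow $Y_s=X_{u(s)}$ converging to a complex curve $Y_\infty$. For graphs with small gradient, the Hausdorff distance is comparable to the $C^0$ distance of the sections. Hence
$$
\operatorname{dist}(Y_s,Y_\infty)\sim s^{-\alpha},\qquad \operatorname{Vol}(Y_s)-\operatorname{Vol}(Y_\infty)\sim s^{-1-2\alpha}. \tag{4.1}
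$$

The preimages $\widetilde Y_s=\pi^{-1}(Y_s)$ are closed, embedded and three-dimensional. Since the fibers of $\pi$ are geodesics, the mean curvature $\widetilde H$ of $\widetilde Y_s$ in the sphere is the horizontal lift of that of $Y_s$. Thus $\widetilde Y_s$ is a mean curvature flow in $\mathbb S^{11}$, and $\widetilde Y_\infty$ is minimal. For $-1\le t<0$, we set
$$
M_t=R(t)\,\widetilde Y_{s(t)},\qquad R(t)=\sqrt{-6t},\qquad s(t)=-\tfrac16\log(-t).
$$
At the point $R\omega$ with $\omega\in\widetilde Y_s$, the Euclidean mean curvature is $(\widetilde H-3\omega)/R$ and the normal velocity is $R'\omega+Rs'\widetilde H$. These agree, because $R'=-3/R$ and $s'=R^{-2}$. So $M_t$ solves (1.1).

Its rescalings $\Sigma_\tau=\sqrt6\,\widetilde Y_{\tau/6}$ converge smoothly to $\Sigma=\sqrt6\,\widetilde Y_\infty$, which solves (1.2). Taking preimages under $\pi$ preserves Hausdorff distances and multiplies volumes by $2\pi$. Moreover, the Gaussian weight is constant on the sphere of radius $\sqrt6$. Both assertions therefore follow from (4.1). ∎

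**Proof of Corollary 2.2.** If (2.2) holds for some $\theta$, it holds for all smaller exponents, so we may assume $\theta<1/2$. Combining it with (2.1) gives
$$
F(\Sigma_\tau)-F(\Sigma)\lesssim\tau^{-1/(1-2\theta)}.
$$
By Corollary 2.1, this requires $1/(1-2\theta)\le1+2\alpha$, that is, $\theta\le\alpha/(1+2\alpha)$. ∎

## 5 Theory for the perturbation equation

We begin with the standard local theory for (3.1).

**Lemma 5.1.** *There is $\varepsilon_1>0$ such that, for smooth $u_0$ with $\|u_0\|_{C^3}\le\varepsilon_1$, equation (3.1) has a unique smooth solution on $[0,2]$, and $\|u(s)\|_{C^2}\lesssim\|u_0\|_{C^3}$. Any two such solutions satisfy*
$$
\|u(s)-\tilde u(s)\|_{C^j}\le C_j\|u_0-\tilde u_0\|\qquad\text{for }1\le s\le2,\ j\ge0. \tag{5.1}
$$

**Proof.** Existence and the first bound follow from the implicit function theorem in parabolic Hölder spaces, applied at the solution $0$. Interior Schauder estimates bound all derivatives for $s\ge1/2$. The difference of two solutions solves a homogeneous linear parabolic system with spatially Lipschitz leading coefficients and bounded lower order coefficients. The energy estimate controls its $L^2$ norm on $[0,2]$ by the initial one, and interior estimates give (5.1). ∎

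The next lemma is a quantitative form of Wirtinger's inequality. It is proved in Appendix A.

**Lemma 5.2.** *There is a smooth first order operator $D(u)=D(\sigma,u,\nabla u)$, defined for small $(u,\nabla u)$ and with values in the $N_X$-valued $(0,1)$-forms, with the following properties. It vanishes exactly where the tangent space of $X_u$ is complex, its linearization at $0$ is $\bar\partial$, and*
$$
\mathcal E(u)=\int_XQ(\sigma,u,\nabla u)\big[D(u),D(u)\big]. \tag{5.2}
$$
*Here $Q$ is a smooth family of symmetric bilinear forms, and $Q(\sigma,0,0)$ is the Euclidean inner product.*

In particular, $\mathcal E\ge0$, with equality only for complex graphs.

We now bring in the deformation space. Embed the germ $\mathcal D$ of the Douady space in $(\mathbb C^d,0)$ with ideal $I\subset\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal. Let $\kappa=(\kappa_1,\dots,\kappa_r)$ be a minimal system of generators of $I$. We extend the universal family to a family of real submanifolds, parametrized by a full neighborhood of $0\in\mathbb C^d$, whose failure to be complex is measured by $\kappa$. This is a differential-geometric version of the classical obstruction calculus [12, 14].

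**Proposition 5.3.** *For $z\in\mathbb C^d$ near $0$, there are sections $U(z)$ of $N_X$ and real-linear maps $\Omega(z)$ from $\mathbb C^r$ to the $N_X$-valued $(0,1)$-forms, both smooth in $(\sigma,z)$, such that:*

1. *$U(0)=0$, and $dU(0)$ is an isomorphism of $\mathbb C^d$ onto $H^0(N_X)$.*
2. *$D(U(z))=\Omega(z)\kappa(z)$.*
3. *The form $\Omega(0)c$ is $\bar\partial$-exact only if $c=0$.*

**Proof.** *Step 1. Local extensions.* By flatness, the universal family is cut out near any point of $X$ by lifts of local defining equations of $X$. We extend these lifts holomorphically to all small $z\in\mathbb C^d$. This gives a finite open cover $(O_i)$ of $X$ and holomorphic submersions $F_i(\cdot,z)$, defined near $\overline{O_i}$ in $Z$, which define the universal family modulo $I$. By the implicit function theorem, $\{F_i(\cdot,z)=0\}$ is the graph of a local section $u_i(z)$. It is smooth in $(\sigma,z)$ and satisfies
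$$
u_i(0)=0,\qquad D(u_i(z))=0.
$$

On overlaps, $F_i$ and $F_k$ generate the same ideal modulo $I$. Locally, we thus have $F_k=GF_i+\sum_j\kappa_jh_j$ with holomorphic $G$ and $h_j$. We evaluate this identity at $\exp_\sigma u_i(z)$. The term $GF_i$ vanishes there. Since $F_k$ vanishes at $\exp_\sigma u_k(z)$, Taylor's formula writes the left-hand side as a smooth invertible linear map applied to $u_i-u_k$. At $z=0$, this map is $dF_k|_{N_X}$. After patching with a partition of unity, we obtain
$$
u_i(z)-u_k(z)=\Gamma_{ik}(z)\kappa(z), \tag{5.3}
$$
where $\Gamma_{ik}$ is smooth and real-linear, and
$$
\Gamma_{ik}(0)c=\sum_jc_j\gamma^j_{ik},\qquad \gamma_{ik}^j=(dF_k|_{N_X})^{-1}h_j\big|_{X,\,z=0}.
$$

The $F_i$ define local flat extensions of the universal family to the base with ideal $\mathfrak mI$. Such extensions form a torsor under the sheaf $N_X\otimes I/\mathfrak mI$, and $\sum_j\gamma^j_{ik}\otimes\kappa_j$ is the difference of the $i$th and the $k$th extension; see [12, Theorem 6.2]. As the $\kappa_j$ form a basis of $I/\mathfrak mI$, each $(\gamma^j_{ik})$ is a well-defined holomorphic Čech cocycle.

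*Step 2. Gluing.* Let $(\chi_i)$ be a partition of unity subordinate to $(O_i)$, and set $U=\sum_i\chi_iu_i$. By (5.3), $u_i-u_k=O(|z|^2)$. Hence the $du_i(0)$ agree on overlaps. They define the canonical isomorphism from the tangent space of $\mathcal D$ to $H^0(N_X)$, which proves the first assertion.

On $O_k$, we have
$$
U=u_k+\sum_i\chi_i\Gamma_{ik}\kappa.
$$
Since $D(u_k)=0$, Taylor's formula gives $D(U)=\Omega_k\kappa$ with smooth $\Omega_k$ and
$$
\Omega_k(0)c=\bar\partial\sum_{i,j}\chi_ic_j\gamma^j_{ik}.
$$
This form does not depend on $k$. It is the Dolbeault representative of $\sum_jc_j[\gamma^j]\in H^1(N_X)$. The second assertion holds with $\Omega=\sum_k\chi_k\Omega_k$.

*Step 3. Independence of the obstructions.* Suppose that $\sum_jc_j[\gamma^j]=0$ for some $c\ne0$. Let $I'$ be the kernel of the map $I\to I/\mathfrak mI\to\mathbb C$ that sends $\kappa_j$ to $c_j$, and let $\mathcal D'\supset\mathcal D$ be the germ it defines. The class $\sum_jc_j[\gamma^j]$ is the obstruction to gluing the local extensions over $\mathcal D'$. So the universal family extends to $\mathcal D'$, and universality yields a retraction $\mathcal D'\to\mathcal D$.

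Because $I\subset\mathfrak m^2$, the composition $\mathcal O_{\mathcal D'}\to\mathcal O_{\mathcal D}\to\mathcal O_{\mathcal D'}$ is the identity on $\mathfrak m/\mathfrak m^2$. It is therefore surjective, and a surjective endomorphism of a Noetherian ring is injective. But it annihilates $I/I'\neq0$, a contradiction. ∎

By the first assertion and the inverse function theorem, every small section decomposes uniquely as
$$
u=U(z)+v,\qquad v\perp H^0(N_X), \tag{5.4}
$$
with $z$ small. The parameter $z$ is a smooth function of the projection of $u$ onto $H^0(N_X)$. In particular, it is Lipschitz with respect to the $L^2$ norm, and $|z|+\|v\|_{C^1}\lesssim\|u\|_{C^1}$. We denote by $\Lambda$ the operator norm of $\Omega(0):\mathbb C^r\to L^2$.

**Proposition 5.4.** *Let $\delta$ be sufficiently small, and suppose that $\|u\|_{C^1}\le\delta$. Then*
$$
\sqrt{\mathcal E(u)}\sim|\kappa(z)|+\|v\|_{H^1},\qquad \sqrt{\mathcal E(U(z))}\le2\Lambda|\kappa(z)|. \tag{5.5}
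$$
*Moreover, for every $\zeta\in\mathbb C^d$ with $|\zeta|\le\delta$,*
$$
|d\kappa(z)\zeta-\kappa(z)|\le\frac{\sqrt{\mathcal E(u)}}{4\Lambda}\quad\Longrightarrow\quad\mathcal E(u)\lesssim\mathcal H(u)\big(|\zeta|+\|v\|\big). \tag{5.6}
$$

**Proof.** Set $S=\Omega(0)\kappa(z)+\bar\partial v$. By ellipticity, $\|\bar\partial v\|\sim\|v\|_{H^1}$ for $v\perp H^0(N_X)$, so $\bar\partial$ has closed range. The map $\Omega(0)$ is injective, and its finite-dimensional image meets this range only in $0$, by Proposition 5.3 and elliptic regularity. Therefore
$$
\|S\|\sim|\kappa(z)|+\|v\|_{H^1}. \tag{5.7}
$$

Taylor's formula gives
$$
D(u)=\Omega(z)\kappa(z)+T(\sigma,z,v,\nabla v)(v,\nabla v), \tag{5.8}
$$
where $T$ is a smooth family of linear maps with $T(\sigma,0,0,0)(v,\nabla v)=\bar\partial v$. Thus $\|D(u)-S\|\lesssim\delta\|S\|$, and (5.2) yields
$$
\mathcal E(u)=(1+O(\delta))\|S\|^2.
$$
This proves (5.5).

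For the last assertion, we differentiate along the path $\lambda\mapsto U(z+\lambda\zeta)+(1+\lambda)v$ at $\lambda=0$. Its velocity is $\varphi=dU(z)\zeta+v$. The hypothesis in (5.6) implies $|d\kappa(z)\zeta|\lesssim\|S\|$. By (5.7) and (5.8), the derivative of $D$ along the path is therefore
$$
S+\Omega(0)\big(d\kappa(z)\zeta-\kappa(z)\big),
$$
up to an error of norm $O(\delta)\|S\|$. The derivative of $Q$ is pointwise $O(\delta)$, because $\|\varphi\|_{C^1}\lesssim\delta$. Consequently,
$$
d\mathcal E(u)\varphi\ge(2-C\delta)\|S\|^2-\tfrac12\sqrt{\mathcal E(u)}\,\|S\|\ge\mathcal E(u).
$$
We conclude with (3.2). ∎

## 6 The model problem

From here on, $X$ is of type $\ell$. We write
$$
z=(x,y)\in\mathbb C^q\times\mathbb C^e,\qquad \rho=|x_0|.
$$
By Nakayama's lemma, we can select the minimal generators $\kappa=\kappa(x)$ among the polynomials (3.4). Each polynomial in (3.4) is then $O(|\kappa|)$ near the origin.

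The $g_j$ vanish on the monomial curve $x_j=\lambda^{q+j}$, and $|\mu|=\rho^\ell$ there. The function $|\kappa|$ thus has a narrow valley along this curve. The next lemma provides two test directions for (5.6). The first moves down the valley. The second moves towards its floor and is much shorter.

**Lemma 6.1.** *Fix $B>0$, and let $x$ be a sufficiently small point with $\rho>0$ and $|\kappa(x)|\le B\rho^\ell$. Then $|\kappa(x)|\gtrsim\rho^\ell$, and there are $\xi,\eta\in\mathbb C^q$ with*
$$
|\xi|\lesssim\rho,\qquad |d\kappa(x)\xi-\kappa(x)|=o(\rho^\ell), \tag{6.1}
$$
$$
|\eta|=o(\rho),\qquad |d\kappa(x)\eta-\kappa(x)|\le2\rho^\ell. \tag{6.2}
$$
*The error terms are uniform as $\rho\to0$.*

**Proof.** If $q=1$, then $\kappa=x_0^\ell$, and we take $\xi=x_0/\ell$ and $\eta=0$. Let $q\ge2$, so that $\ell>3$.

On $\{x_0\ne0\}$, we introduce
$$
\lambda=\frac{x_1}{x_0},\qquad b_j=\frac{g_j}{x_0^2}\quad(1\le j<q).
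$$
Define polynomials in $(\lambda,b)$ by $P_0=1$, $P_1=\lambda$ and $P_{j+1}=\lambda P_j+b_j$. By induction, $x_j=x_0P_j$ for $0\le j\le q$. For $j=q$, this reads $x_0=P_q$. Hence
$$
x_j=P_qP_j,\qquad g_j=b_jP_q^2,\qquad \mu=P_q^aP_\nu. \tag{6.3}
$$
Conversely, the first of these formulas inverts the map $x\mapsto(\lambda,b)$ wherever $P_q\neq0$. So $(\lambda,b)$ are holomorphic coordinates.

The hypothesis gives $|b|\lesssim\rho^{\ell-2}=o(\rho)$. Now
$$
x_0=\lambda^q+\sum_{j=1}^{q-1}\lambda^{q-1-j}b_j.
$$
For small $\rho$, this excludes $|\lambda|\ge1$, and it then shows that $\lambda^q=(1+o(1))x_0$. Thus $|b|=o(|\lambda|^q)$. In terms of the vector fields $E=\lambda\partial_\lambda$ and $Y=\sum_jb_j\partial_{b_j}$, we obtain for $0\le j\le q$ that
$$
P_j=(1+o(1))\lambda^j,\qquad EP_j=(j+o(1))P_j,\qquad YP_j=o(1)P_j.
$$

We insert this into (6.3). It follows that $|\mu|=(1+o(1))\rho^\ell$, which gives the lower bound on $|\kappa|$. Furthermore, $|x|+|Ex|\lesssim\rho$ and $|Yx|=o(\rho)$, and
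$$
Eg_j=(2q+o(1))g_j,\qquad Yg_j=(1+o(1))g_j,
$$
$$
E\mu=(p+o(1))\mu,\qquad Y\mu=o(1)\mu.
$$
The monomials $x_j^{p+1}$ and their derivatives along $E$ and $Y$ are $O(\rho^{p+1})=o(\rho^\ell)$. The values at $x$ of
$$
\xi=\frac1pE+\Big(1-\frac{2q}p\Big)Y,\qquad \eta=Y
$$
therefore satisfy (6.1) and (6.2). ∎

## 7 Dynamical system arguments

Through (5.4), we regard $\rho$ as a function of $u$. The slow solutions will be those that lie in the region
$$
\mathcal T=\Big\{u:\ \sqrt{\mathcal E(u)}<8\Lambda\rho^\ell\Big\}.
$$
Inside $\mathcal T$, there is too little energy for $\rho$ to change quickly. On its boundary, the energy decreases much faster, in relative terms, than $\rho$ does. The comparison of an energy with a power of the distance goes back to [15].

**Lemma 7.1.** *Suppose that $\|u\|_{C^1}\le\delta$, $\rho>0$ and $\sqrt{\mathcal E}\le8\Lambda\rho^\ell$. If $\delta$ is small, then*
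$$
\mathcal E\sim\rho^{2\ell},\qquad \mathcal E^{1-\frac1{2\ell}}\lesssim\mathcal H. \tag{7.1}
$$
*If, in addition, $\sqrt{\mathcal E}=8\Lambda\rho^\ell$, then*
$$
\mathcal E\le o(1)\,\rho\,\mathcal H\qquad\text{as }\delta\to0. \tag{7.2}
$$

**Proof.** By (5.5), $|\kappa|+\|v\|\lesssim\rho^\ell$. So Lemma 6.1 applies with a fixed $B$, and $\mathcal E\gtrsim|\kappa|^2\gtrsim\rho^{2\ell}$. Note also that $\|v\|=o(\rho)$.

In view of (6.1), we may use (5.6) with $\zeta=(\xi,0)$. This gives $\mathcal E\lesssim\rho\mathcal H$, and (7.1) follows.

If $\sqrt{\mathcal E}=8\Lambda\rho^\ell$, the second bound in (6.2) is exactly the hypothesis of (5.6) for $\zeta=(\eta,0)$. Since $|\eta|+\|v\|=o(\rho)$, we obtain (7.2). ∎

**Proposition 7.2 (Invariant region).** *There are $\delta,c>0$ with the following property. Let $u$ solve (3.1) on $[0,s_1]$ with $\|u(s)\|_{C^1}\le\delta$, and let $u(0)\in\mathcal T$. Then, for all $s\in(0,s_1]$,*
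$$
u(s)\in\mathcal T\qquad\text{and}\qquad\rho(s)\ge\min\Big\{\frac{\rho(0)}2,\ c\,s^{-\alpha}\Big\}. \tag{7.3}
$$

**Proof.** We first prove the lower bound for as long as $u$ stays in $\mathcal T$. By (3.3), $|\rho'|\lesssim\mathcal H$. For $s'<s$, the Cauchy–Schwarz inequality thus gives
$$
|\rho(s)-\rho(s')|\lesssim\sqrt{s-s'}\,\sqrt{\mathcal E(s')}\lesssim\sqrt s\,\rho(s')^\ell.
$$
If $\rho(s)<\rho(0)/2$, we choose $s'$ with $\rho(s')=2\rho(s)$. Then $\rho(s)\lesssim\sqrt s\,\rho(s)^\ell$, which means $\rho(s)\ge cs^{-\alpha}$.

Suppose now that $s_*$ is the first time at which $u\notin\mathcal T$. The lower bound shows that $\rho(s_*)>0$. The function $\mathcal E-64\Lambda^2\rho^{2\ell}$ is negative before $s_*$ and vanishes at $s_*$, so its derivative there is nonnegative. On the other hand, (7.2) shows that $\mathcal H(s_*)>0$ and
$$
\frac d{ds}\big(\mathcal E-64\Lambda^2\rho^{2\ell}\big)\le-\mathcal H^2+C\,\frac{\mathcal E}{\rho}\,\mathcal H\le-(1-o(1))\mathcal H^2.
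$$
For small $\delta$, this is a contradiction. ∎

We fix this $\delta$. It remains to ensure that solutions stay small, which we do by Łojasiewicz's length estimate, as in [20].

**Lemma 7.3.** *Let $C_0>0$, let $\varepsilon$ be sufficiently small, and let $\|u_0\|_{C^3}\le\varepsilon$. Suppose that the solution satisfies*
$$
\mathcal E^{1-\frac1{2\ell}}\le C_0\mathcal H \tag{7.4}
$$
*on every interval $[0,s_1]$ on which $\|u\|_{C^1}\le\delta$. Then it is global, satisfies $\|u(s)\|_{C^2}\lesssim\varepsilon^{1/\ell}$, and converges smoothly to a section $u_\infty$ with $\mathcal E(u_\infty)=0$. For $s\ge1$, and uniformly in $u_0$,*
$$
\mathcal E(s)\lesssim s^{-1-2\alpha},\qquad\|u(s)-u_\infty\|_{C^j}\lesssim s^{-\alpha}. \tag{7.5}
$$

**Proof.** If $\mathcal E$ vanishes at some time, the solution is stationary from then on. While $\mathcal E>0$, (3.3) and (7.4) give $\|\partial_su\|\lesssim-\frac d{ds}\mathcal E^{1/(2\ell)}$. On any interval as in the statement, we thus have
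$$
\|u(s)-u(s')\|\lesssim\mathcal E(s')^{\frac1{2\ell}}\qquad\text{for }s'\le s. \tag{7.6}
$$
Since $\mathcal E(0)\lesssim\varepsilon^2$, it follows that $\|u(s)\|\lesssim\varepsilon^{1/\ell}$.

Choose $\varepsilon_2\le\varepsilon_1$ so that data of $C^3$ norm at most $\varepsilon_2$ have solutions with $\|u\|_{C^1}\le\delta$ on $[0,2]$. Suppose that $\|u(i)\|_{C^3}\le\varepsilon_2$ for $i=0,\dots,k$. Then (7.6) holds on $[0,k+2]$, and (5.1) with $\tilde u=0$ yields
$$
\|u(k+1)\|_{C^3}\lesssim\|u(k)\|\lesssim\varepsilon^{1/\ell}.
$$
For small $\varepsilon$, this closes the induction. The solution is therefore global and obeys the asserted $C^2$ bound. By (5.1), it is bounded in every $C^j$ for $s\ge1$.

Integrating $\mathcal E'\le-C_0^{-2}\mathcal E^{2-1/\ell}$ gives the first bound in (7.5), because $\ell/(\ell-1)=1+2\alpha$. By (7.6), $u(s)$ converges in $L^2$ at the rate $s^{-\alpha}$, and hence smoothly. The limit has zero excess and is thus stationary. Applying (5.1) with $\tilde u=u_\infty$, starting from integer times, gives the second bound. ∎

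## 8 Asymptotics for the perturbation equation

We can now prove the two main theorems.

**Proof of Theorem 3.1.** For small $\varepsilon$, let $\mathcal U$ be the set of smooth $u_0\in\mathcal T$ with $\|u_0\|_{C^3}<\varepsilon$. This set is open. Let $z=(x,0)$, where $x_j=\lambda^{q+j}$ and $\lambda\ne0$ is small. Then $g_j=0$ and $|\kappa|\le2\rho^\ell$, so (5.5) gives
$$
\sqrt{\mathcal E(U(z))}\le4\Lambda\rho^\ell.
$$
Hence $U(z)\in\mathcal U$, and $0$ lies in the closure of $\mathcal U$.

Let $u_0\in\mathcal U$. By Proposition 7.2 and Lemma 7.1, the hypothesis of Lemma 7.3 is satisfied. This gives global existence, convergence to a complex graph, and the upper bounds.

For the lower bounds, (7.3) shows that $\rho(s)\gtrsim s^{-\alpha}$ for $s\ge1$. By (7.1),
$$
\mathcal E(s)\gtrsim s^{-2\ell\alpha}=s^{-1-2\alpha}.
$$
Finally, $\mathcal E(u_\infty)=0$ forces $\kappa=0$, and hence $\rho(u_\infty)=0$. As $\rho$ is Lipschitz in $L^2$,
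$$
\|u(s)-u_\infty\|_{C^j}\gtrsim\|u(s)-u_\infty\|\gtrsim\rho(s)\gtrsim s^{-\alpha}.\qquad∎
$$

**Remark 8.1.** The function $\rho$ vanishes on every small complex graph. The last estimate therefore bounds the distance from $u(s)$ to all of them. Replacing $u_\infty$ by a time-dependent complex graph does not improve the rate.

**Proof of Theorem 3.2.** *Step 1. The dichotomy.* Here $\kappa=x_0^\ell$. For any small $u$, we may apply (5.6) with $\zeta=(x_0/\ell,0)$. Together with (5.5), this gives
$$
\mathcal E\lesssim\mathcal H\,(\rho+\|v\|)\lesssim\mathcal H\,\mathcal E^{\frac1{2\ell}}.
$$
So Lemma 7.3 applies to all small initial data. By (5.5), the limit has the form $U(0,y_\infty)$. By (5.1) and the uniformity in (7.5), the point $y_\infty\in\mathbb C^e$ depends continuously on $u_0$.

If the solution enters $\mathcal T$, it remains there, and the preceding proof gives the rates of Theorem 3.1. By continuous dependence, this happens for an open set of initial data.

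Otherwise, $|\kappa|=\rho^\ell\le\sqrt{\mathcal E}/(8\Lambda)$ at all times. Then (5.6) applies with $\zeta=0$ and yields $\sqrt{\mathcal E}\lesssim\mathcal H$. It follows that $\mathcal E$ decays exponentially and that $\|\partial_su\|\lesssim-\frac d{ds}\sqrt{\mathcal E}$. Therefore
$$
\|u(s)-u_\infty\|\lesssim e^{-c_0s}, \tag{8.1}
$$
where $c_0>0$ does not depend on $\varepsilon$. By (5.1), the same holds in every $C^j$. We call such solutions *fast*.

*Step 2. Separation of fast solutions.* Let $\mathcal L$ be the Jacobi operator of $X$, so that (3.1) linearizes to $\partial_sw+\mathcal Lw=0$. Lemma 5.2 shows that $\langle\mathcal Lw,w\rangle=2\|\bar\partial w\|^2$. By the $C^2$ bound of Lemma 7.3, the difference $w$ of two small solutions satisfies
$$
\|\partial_sw+\mathcal Lw\|_{H^{-1}}\lesssim\varepsilon^{1/\ell}\|w\|_{H^1}.
$$
Write $w=w_0+w_1$ with $w_0\in H^0(N_X)$ and $w_1\perp H^0(N_X)$, and set $G=\|w_0\|^2-\|w_1\|^2$. For small $\varepsilon$,
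$$
G'\ge c\|w_1\|_{H^1}^2-C\varepsilon^{1/\ell}\big(\|w_0\|^2+\|w_1\|^2_{H^1}\big)\ge-C\varepsilon^{1/\ell}G.
$$
If the initial data differ by a nonzero element of $H^0(N_X)$, then $G(0)>0$ and
$$
\|w(s)\|^2\ge G(0)\,e^{-C\varepsilon^{1/\ell}s}.
$$
We choose $\varepsilon$ so that $C\varepsilon^{1/\ell}<2c_0$. By (8.1), two such solutions cannot both be fast and have the same limit.

*Step 3. Density.* Suppose that all initial data near some $u_0$ were fast. By Step 2, the map that sends $h$ to the limit parameter $y_\infty$ of $u_0+h$ would be a continuous injection from an open subset of $H^0(N_X)\cong\mathbb C^{1+e}$ into $\mathbb C^e$. This contradicts the invariance of domain. ∎

## Appendices

### A Expansion of the area

**Proof of Lemma 5.2.** Let $J$ and $\omega$ be the complex structure and the Kähler form of $Z$, and let $m=\dim_{\mathbb C}X$. We compose the differential of $\sigma\mapsto\exp_\sigma u(\sigma)$ with parallel transport back along the normal geodesic. The result has the form
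$$
T_\sigma X\to T_\sigma X\oplus N_{X,\sigma},\qquad V\mapsto(PV,LPV).
$$
Here $P$ and $L$ are smooth functions of $(\sigma,u,\nabla u)$, the map $P$ is close to the identity, and
$$
L=\nabla^\perp u+O(|u|^2+|\nabla u|^2).
$$

Parallel transport preserves both the metric and $J$. The tangent space of $X_u$ is therefore complex exactly if
$$
D(u):=L^{0,1}=\tfrac12(L+JLJ)
$$
vanishes. Since the normal connection is the Chern connection of $N_X$, the linearization of $D$ is $\bar\partial$.

The form $\omega^m/m!$ is closed and restricts to the volume form of $X$. By Stokes' theorem,
$$
\mathcal E(u)=\int_XW(L)\det P,\qquad W(L)=\sqrt{\det(1+L^{T}L)}-\frac{(\omega+L^*\omega)^m}{\omega^m}.
$$
By Wirtinger's inequality, $W\ge0$, with equality if $L^{0,1}=0$. So $W$ and its differential vanish on this linear subspace. Taylor's formula then writes $W(L)$ as a quadratic form in $L^{0,1}$ whose coefficients are smooth in $L$. At $L=0$, this form is the Euclidean one, because
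$$
W(L)=\tfrac12|L|^2-\tfrac12\big(|L^{1,0}|^2-|L^{0,1}|^2\big)+O(|L|^4)=|L^{0,1}|^2+O(|L|^4).
$$
Multiplying by $\det P$ gives (5.2). ∎

### B Curves with prescribed deformation space

We use the following part of Vakil's theorem [23, Main Theorem 1.1]. Consider the equivalence relation on pointed schemes generated by smooth pointed morphisms. Then *every pointed scheme of finite type over $\mathbb Z$ is equivalent to a point of the Hilbert scheme of nonsingular surfaces in $\mathbb P^5$.*

To pass from surfaces to curves, we take a hypersurface section of high degree, following Fantechi and Pardini [11] and [23]. We include this step because we need the ambient space to remain fixed.

**Proof of Proposition 3.3.** *Step 1. A surface.* We apply Vakil's theorem to $\operatorname{Spec}\mathbb Z[x]/I_\ell$ at its point of characteristic zero and extend scalars to $\mathbb C$. The origin is the only complex point of this scheme, and smooth morphisms are analytically locally projections. We obtain a smooth surface $Y\subset\mathbb{CP}^5$ at which the germ of the Hilbert scheme agrees with $V_\ell$ up to smooth factors on either side.

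*Step 2. A curve.* By Serre duality and Serre vanishing, we can choose $k$ so large that
$$
H^0(N_Y(-k))=H^1(N_Y(-k))=H^1(\mathcal O_Y(k))=0. \tag{B.1}
$$
Let $X\subset Y$ be a smooth hypersurface section of degree $k$. We claim that both projections from the flag Hilbert scheme are smooth at the pair $(X,Y)$. We verify the lifting criterion for a small extension $R'\to R$ of local Artinian $\mathbb C$-algebras and a deformation $X_R\subset Y_R$.

Suppose first that a lift $X_{R'}$ is given. Locally, we can lift the three equations of $Y_R$ to the ideal of $X_{R'}$, and this defines a flat lift of $Y_R$ containing $X_{R'}$. Such local lifts form a torsor under $N_Y(-X)=N_Y(-k)$. By (B.1), they can be glued, and in a unique way.

Suppose next that a lift $Y_{R'}$ is given. The subscheme $X_R$ is a relative Cartier divisor in $Y_R$, and $\mathcal O(X_R)\otimes\mathcal O(-k)$ is a deformation of the trivial line bundle. It is thus the exponential of a class in $H^1(\mathfrak m_R\mathcal O_{Y_R})$. This class lifts to $R'$, because $H^1(\mathcal O_{Y_{R'}})$ is free and compatible with base change [8, Théorème 5.5]. Hence $\mathcal O(X_R)$ lifts to $Y_{R'}$. Its defining section lifts by the last identity in (B.1), and the zero set is the required lift of $X_R$.

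This proves the claim. The germ $\mathcal D$ of the Hilbert scheme at $X$ therefore satisfies
$$
\mathcal D\times(\mathbb C^i,0)\cong V_\ell\times(\mathbb C^j,0)
$$
for some $i,j\ge0$.

*Step 3. Cancellation.* Under this isomorphism, the projection onto $\mathbb C^i$ becomes a map $\psi:V_\ell\times\mathbb C^j\to\mathbb C^i$ with zero fiber $\mathcal D$. Its restriction to the reduced space $\{0\}\times\mathbb C^j$ has a section and is thus a submersion. We extend $\psi$ holomorphically to a neighborhood of the origin in $\mathbb C^q\times\mathbb C^j$. Then $x$, $\psi$ and $j-i$ further functions form a coordinate system. In these coordinates, $\mathcal D=V_\ell\times(\mathbb C^{j-i},0)$, so $X$ is of type $\ell$. ∎
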